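\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Universality at the edge]{A Characterization of Edge Universality on the Classical Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which measures obey the Bessel kernel universality limit, on the classical scale $n^{-2}$, at the right endpoint of their support. The limit holds if and only if the mass near the endpoint varies regularly, the measure is regular, and the intervals on which it is thin are short in the sense of Beurling and Malliavin. The last condition cannot be omitted, even for weights that are positive and smooth inside $(-1,1)$. It follows from a square Dini condition, which is sharp. In the bulk, the same method gives the M\'at\'e--Nevai--Totik asymptotics for Christoffel functions almost everywhere, with no Szeg\H{o} condition.
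\end{abstract}
\maketitle

\section{Results}

Let $\mu$ be a finite positive Borel measure on $\R$ whose support $\Sigma$ is compact and has positive logarithmic capacity. Let $w$ be the density of its absolutely continuous part, let $p_n(x)=\gamma_nx^n+\cdots$, $\gamma_n>0$, be its orthonormal polynomials, and put
\[
K_n(x,y)=\sum_{k=0}^{n-1}p_k(x)p_k(y).
\]
We write $\omega$ for the equilibrium measure of $\Sigma$, and $g_\Sigma(z)=\int\log|z-t|\,d\omega(t)-\log\capa\Sigma$ for the Green function. The measure is \emph{regular} \cite{ST} if $\gamma_n^{1/n}\to1/\capa\Sigma$. For $\alpha>-1$, the Bessel kernel and its entire version are
\[
\JJ_\alpha(a,b)=\frac{J_\alpha(\sqrt a)\sqrt b\,J_\alpha'(\sqrt b)-J_\alpha(\sqrt b)\sqrt a\,J_\alpha'(\sqrt a)}{2(a-b)},\qquad
\JJ^*_\alpha(a,b)=\frac{\JJ_\alpha(a,b)}{a^{\alpha/2}b^{\alpha/2}}.
\]
Let $w^{(\alpha,\beta)}(x)=(1-x)^\alpha(1+x)^\beta$, where $\alpha,\beta>-1$. Extending a result of Kuijlaars and Vanlessen \cite{KV} for analytic $h$, Lubinsky \cite{Lub} proved the following.

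\begin{theorem}\label{t:lub}
Let $\mu$ be regular with $\Sigma=[-1,1]$. Suppose that $d\mu=hw^{(\alpha,\beta)}dx$ near $1$, where $h$ is continuous and positive at $1$. Then, with $c=2^\beta h(1)$, locally uniformly for $a,b>0$,
\begin{equation}\label{e:lub}
\lim_{n\to\infty}\frac{c}{(2n^2)^{\alpha+1}}K_n\Big(1-\frac a{2n^2},1-\frac b{2n^2}\Big)=\JJ^*_\alpha(a,b).
\end{equation}
\end{theorem}

Danka \cite{D}, following Danka and Totik \cite{DT}, allowed general compact supports, with the same local hypothesis. Eichinger, Luki\'c and Woracek \cite{ELW}, continuing \cite{ELS}, then settled the question of the \emph{shape} of the limit. Suppose that $\max\Sigma=1$, and let
\[
M(t)=\mu([1-t,1]).
\]
They showed that the Bessel kernel appears whenever $M$ is regularly varying at $0$ with index $\alpha+1$, that is, $M(\lambda t)/M(t)\to\lambda^{\alpha+1}$ as $t\to0+$ for each $\lambda>0$. They also proved a converse. However, their scale is defined through the unknown quantity $K_n(1,1)$. To our knowledge, it has been identified with the scale $n^{-2}$ of \eqref{e:lub} only under hypotheses like those of Theorem \ref{t:lub}. We find exactly when the two agree.

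The constant in the scale is
\[
\kappa=\lim_{t\to0+}\frac{g_\Sigma(1+t)}{\sqrt{2t}}\in(0,\infty].
\]
It equals $1$ for $\Sigma=[-1,1]$, and is finite if $\Sigma$ contains an interval $[1-\rho,1]$. Our new condition is best stated in the variable $s$, where $x=1-s^2/2$. Let $\sigma$ be the even measure on the $s$-axis whose image under this map is $\mu$, and let $m(r)=\sigma([-r,r])$.

Consider a closed interval $I$ whose length and distance from $0$ satisfy $0<|I|\le d(I):=\dist(0,I)$. Given $N>0$, put $k=\lceil N|I|\rceil$. We call $I$ \emph{$N$-thin} if some real monic polynomial $q$ of degree $k$ satisfies
\begin{equation}\label{e:thin}
\int_Iq^2\,d\sigma\le\Big(\frac{|I|}{16}\Big)^{2k}m(d(I)).
\end{equation}
For $0<\delta<1$, define
\[
W(\delta)=\sup\sum_I\Big(\frac{|I|}{d(I)}\Big)^2,
\]
where the supremum is over all $N>0$ and all finite families of disjoint $N$-thin intervals contained in $\{s:1/(\delta N)\le|s|\le\delta\}$. The condition is
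\begin{equation}\tag{W}
\lim_{\delta\to0+}W(\delta)=0 .
\end{equation}
Our main result is:

\begin{theorem}\label{t:main}
Let $\max\Sigma=1$, $\kappa<\infty$ and $\alpha>-1$. The following are equivalent.

\emph{(I)} Uniformly for $a,b$ in compact subsets of $\C$,
\[
\lim_{n\to\infty}\frac{1}{K_n(1,1)}K_n\Big(1-\frac a{2\kappa^2n^2},1-\frac b{2\kappa^2n^2}\Big)=\frac{\JJ^*_\alpha(a,b)}{\JJ^*_\alpha(0,0)}.
\]

\emph{(II)} $M$ is regularly varying at $0$ with index $\alpha+1$, $\mu$ is regular, and \emph{(W)} holds.

When they hold,
\begin{equation}\label{e:chr}
\lim_{n\to\infty}K_n(1,1)\,M\Big(\frac2{\kappa^2n^2}\Big)=\frac1{\Gamma(\alpha+2)^2}.
\end{equation}
\end{theorem}

The next theorem gives a simple test for (W), and shows that (W) does not follow from the other two conditions. We use $|\cdot|$ for Lebesgue measure.

\begin{theorem}\label{t:dini}
\emph{(a)} Let $\mu$ be regular, with $\max\Sigma=1$ and $\kappa<\infty$, and let $M$ be regularly varying at $0$ with index $\alpha+1>0$. Suppose that for some $c>0$ the function
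\[
\Theta(t)=\frac1t\,\big|\{x\in[1-t,1]:(1-x)w(x)<cM(1-x)\}\big|
\]
satisfies $\int_0^1\Theta(t)^2\,dt/t<\infty$. Then \emph{(I)} and \eqref{e:chr} hold.

\emph{(b)} Let $\Theta_0:(0,1]\to(0,1]$ be nondecreasing, with $\Theta_0(0+)=0$ and $\int_0^1\Theta_0(t)^2\,dt/t=\infty$. There is $h\in C^\infty[-1,1)$ with $0<h\le1$ and
\[
|\{x\in[1-t,1):h(x)\ne1\}|\le t\,\Theta_0(t),\qquad0<t\le1,
\]
such that $d\mu=hw^{(\alpha,\beta)}dx$ is regular and $M(t)/t^{\alpha+1}\to2^\beta/(\alpha+1)$, but
\[
\limsup_{n\to\infty}n^{-2\alpha-2}K_n(1,1)=\infty .
\]
In particular, \emph{(I)} fails.
\end{theorem}

In the bulk, the analogue of (W) turns out to hold at almost every point where $w>0$. This yields:

\begin{theorem}\label{t:bulk}
For almost every $x$ with $w(x)>0$ we have $K_n(x,x)=O(n)$. If $\mu$ is regular, then for almost every such $x$,
\begin{equation}\label{e:mnt}
\lim_{n\to\infty}\frac{K_n(x,x)}n=\frac{\omega'(x)}{w(x)},
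\end{equation}
and, locally uniformly for $a,b\in\C$,
\[
\lim_{n\to\infty}\frac1{K_n(x,x)}K_n\Big(x+\frac a{n\omega'(x)},x+\frac b{n\omega'(x)}\Big)=\frac{\sin\pi(a-b)}{\pi(a-b)}.
\]
\end{theorem}

\noindent\textbf{Remarks}

(a) Let $\Sigma=[-1,1]$ and $c>0$. We have $1/\JJ_\alpha^*(0,0)=4^{\alpha+1}\Gamma(\alpha+1)\Gamma(\alpha+2)$. So Theorem \ref{t:main} says that \eqref{e:lub} holds locally uniformly in $\C^2$ if and only if $M(t)/t^{\alpha+1}\to c/(\alpha+1)$, $\mu$ is regular, and (W) holds.

(b) Under the hypotheses of Theorem \ref{t:lub}, $\Theta$ vanishes near $0$ for small $c$. Theorem \ref{t:dini}(a) also allows a singular part, and gaps in the support that accumulate at $1$.

(c) The limit \eqref{e:mnt} is due to M\'at\'e, Nevai and Totik \cite{MNT}, and for general supports to Totik \cite{T1}, when $\log w$ is integrable on an interval about $x$. See also \cite{F} and the recent account in \cite{BN}. We have not found it in the literature without that condition. Theorem \ref{t:bulk} applies, for example, whenever $\Sigma=[-1,1]$ and $w>0$ a.e.\ there.

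(d) For a regular measure on $I$, the minimum of the integral in \eqref{e:thin} behaves in the $k$th root sense like $(|I|/4)^{2k}$. Thus a thin interval is one where regularity fails badly at the appropriate degree. The sum defining $W$ is that of Beurling and Malliavin \cite{BM}, which also governs Poltoratski's solution of the type problem \cite{P}. For sets, related criteria for smoothness of Green functions are due to Benedicks \cite{B} and to Carleson and Totik \cite{CT}. The square Dini condition occurs in that setting in \cite{T2}.

(e) If $\kappa=\infty$, our proof shows that (I) cannot hold with any finite constant in place of $\kappa$. We do not treat the endpoints of bounded gaps of $\Sigma$, which are allowed in \cite{D}.

\medskip
In Section 2 we express the scale of \cite{ELW} as a logarithmic integral of the Christoffel function. In Section 3 we compare the part of that integral near the point with $W$. Section 4 deals with the remaining part and proves Theorem \ref{t:main}. Theorems \ref{t:dini} and \ref{t:bulk} are proved in Section 5.

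The letters $C,c,C_1,\dots$ stand for positive constants that may depend on the measure, but not on $n,N,\delta$, or on the points and intervals considered. Unnumbered constants may change from line to line. We write $A\sim B$ if $c\le A/B\le C$. Estimates involving $n$ are meant for large $n$.

\section{Christoffel functions}

To treat the edge and the bulk together, we now let $\sigma$ be any finite positive measure on $\R$, not necessarily even, with compact support $S$. With $m(r)=\sigma([-r,r])$, we assume that
\begin{equation}\label{e:H}
m\text{ is regularly varying at }0\text{ with index }2\nu>0,\qquad\lim_{r\to0+}\frac{\sigma([0,r])}{m(r)}=\frac12 .
\end{equation}
Thin intervals and $W$ are defined as before. From now on $p_n,\gamma_n,K_n$ refer to $\sigma$, and those of $\mu$ carry a superscript. Fix an integer $L>2\nu$. By Potter's bounds for regularly varying functions,
\begin{equation}\label{e:dbl}
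m(\lambda r)\le C\lambda^Lm(r),\qquad\lambda\ge1,\ 0<r\le1 .
\end{equation}
Since $K_n(0,0)\to\infty$, we can choose $\tau_n\to\infty$ with
\begin{equation}\label{e:tau}
\lim_{n\to\infty}\Gamma(\nu+1)^2\,m(2/\tau_n)\,K_n(0,0)=1 .
\end{equation}
Let $\Lambda_\nu(z)=\Gamma(\nu+1)(2/z)^\nu J_\nu(z)$. We use the following case of \cite[Definition 1.5 and Theorem 1.6]{ELW}. \emph{Under \eqref{e:H}, $K_{n+1}(0,0)/K_n(0,0)\to1$, and locally uniformly in $\C^2$,}
\begin{equation}\label{e:elw}
\cK_n(z,\zeta):=\frac{K_n(z/\tau_n,\zeta/\tau_n)}{K_n(0,0)}\to\KK(z,\zeta):=\frac{z\Lambda_\nu(z)\Lambda_{\nu-1}(\zeta)-\zeta\Lambda_\nu(\zeta)\Lambda_{\nu-1}(z)}{z-\zeta}.
\end{equation}
(In \cite{ELW} the kernel is written with Kummer functions. Kummer's second formula and the duplication formula for $\Gamma$ give the present form and normalization.) In particular $\tau_{n+1}/\tau_n\to1$. The standard asymptotics of Bessel functions give, for $z\in\C$ and $y\ge1$,
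\begin{equation}\label{e:bes}
\KK(z,\bar z)\le C(2+|z|)^Ce^{2|\im z|},\qquad\KK(iy,-iy)=\Lambda_\nu(iy)\Lambda_{\nu-1}(iy)\ge cy^{-C}e^{2y}.
\end{equation}
Define
\[
U_n(z)=\tfrac12\log\cK_n(z,\bar z).
\]
This function is continuous and subharmonic in $\C$, symmetric about $\R$, and $O(\log|z|)$ at infinity.

\begin{theorem}\label{t:int}
Assume \eqref{e:H}. Then
\begin{equation}\label{e:apriori}
\int_\R\frac{|U_n(t)|}{1+t^2}\,dt\le C,\qquad U_n(z)\le C(1+|z|)\quad(z\in\C),
\end{equation}
and for $R\ge2$,
\begin{equation}\label{e:int}
\limsup_{n\to\infty}\bigg|\frac1\pi\int_{|t|\ge R}\frac{U_n^+(t)}{t^2}\,dt-1\bigg|\le C\,\frac{\log R}R .
\end{equation}
\end{theorem}

In the original variable, \eqref{e:int} says that $\tau_n$ is asymptotically
\[
\frac1{2\pi}\int_{|s|\ge R/\tau_n}\log^+\frac{K_n(s,s)}{K_n(0,0)}\,\frac{ds}{s^2}.
\]

\begin{proof}
We first show that
\begin{equation}\label{e:low}
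U_n(t)\ge-C\log(2+|t|),\qquad t\in\R .
\end{equation}
By \eqref{e:elw}, there are $c_0$ and $j_0$ such that $K_j(s,s)\ge K_j(0,0)/2$ for $j\ge j_0$ and $|s|\le c_0/\tau_j$. This gives \eqref{e:low} for $|t|\le c_0$. If $c_0/\tau_n<|s|\le c_0/\tau_{j_0}$, take the largest $j<n$ with $|s|\le c_0/\tau_j$. Then $|s|\sim1/\tau_j$, so
\[
K_n(s,s)\ge K_j(s,s)\ge c/m(|s|).
\]
For larger $|s|$ the same bound follows from $K_n(s,s)\ge1/\sigma(\R)$. Since $K_n(0,0)\sim1/m(1/\tau_n)$, \eqref{e:dbl} now gives \eqref{e:low}.

Let $\cP_zF$ denote the Poisson integral of $F$ at a point $z$ of the upper half-plane. A polynomial $f$ satisfies $\log|f(z)|\le\cP_z\log|f|$, with equality if it has no zeros in that half-plane. Taking $f=\cK_n(\cdot,\bar z)$ and using Cauchy--Schwarz, we obtain
\begin{equation}\label{e:poi}
U_n(z)\le\cP_zU_n .
\end{equation}

The main point is a reverse inequality, for which we use the de Branges function of the kernel. By the Christoffel--Darboux formula,
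\[
\cK_n(z,\zeta)=\frac{A(z)B(\zeta)-B(z)A(\zeta)}{z-\zeta},
\]
where $A,B$ are real polynomials without common zeros, and $A/B$ maps the upper half-plane into itself. Fix $y\ge1$, and put $\Delta=\cK_n(iy,-iy)$ and
\[
E(z)=(z+iy)\cK_n(z,-iy)=A(z)\overline{B(iy)}-B(z)\overline{A(iy)} .
\]
At a zero of $E$, the value of $A/B$ lies in the open lower half-plane, and hence so does that zero. Therefore $\psi=-\im(E'/E)$ is positive, bounded and harmonic in the closed upper half-plane. For real $t$, direct calculation gives
\[
|E(t)|^2\psi(t)=(A'B-B'A)(t)\,\im\big(A(iy)\overline{B(iy)}\big)=y\Delta\,\cK_n(t,t).
\]
Take logarithms and apply $\cP_{iy}$. Jensen's inequality gives $\cP_{iy}\log\psi\le\log\psi(iy)$, and $|E(iy)|=2y\Delta$. Hence
\[
2\cP_{iy}U_n\le\log\frac{|E(iy)|^2\psi(iy)}{y\Delta}\le\log\big(2|E'(iy)|\big).
\]
As $n\to\infty$, $E'(iy)$ tends to the derivative of $(z+iy)\KK(z,-iy)$ at $z=iy$. This is $O(y^Ce^{2y})$, by Cauchy's estimate, Cauchy--Schwarz and \eqref{e:bes}. Together with \eqref{e:poi} and \eqref{e:bes}, this shows that
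\[
\limsup_{n\to\infty}|\cP_{iy}U_n-y|\le C\log(1+y),\qquad y\ge1 .
\]
By \eqref{e:low} we may replace $U_n$ by $U_n^+$ here. Thus
\begin{equation}\label{e:two}
\limsup_{n\to\infty}\bigg|\frac1\pi\int_\R\frac{U_n^+(t)}{t^2+y^2}\,dt-1\bigg|\le C\,\frac{\log(1+y)}y .
\end{equation}

The case $y=1$ and \eqref{e:low} give the first bound in \eqref{e:apriori}. For the second, let $r=1+|z|$. Bound $U_n(z)$ by the area mean of $U_n$ over the disc with centre $z$ and radius $r$, and use symmetry and \eqref{e:poi}. The area integral of $\im\zeta/|\zeta-t|^2$ over $\{|\zeta|<2r,\ \im\zeta>0\}$ is at most $Cr^3/(r^2+t^2)$. So
\[
U_n(z)\le Cr\int_\R\frac{U_n^+(t)}{r^2+t^2}\,dt\le Cr .
\]

Finally, compare the integral in \eqref{e:int} with that in \eqref{e:two} for $y=R$. By \eqref{e:elw} and \eqref{e:bes}, the range $|t|\le R^2$ contributes at most $C(\log R)/R$ to each of them as $n\to\infty$. For $|t|>R^2$ the two kernels differ by at most $R^{-2}t^{-2}$, and we use \eqref{e:apriori}.
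\end{proof}

\section{Localization}

The part of the integral \eqref{e:int} that comes from a small neighborhood of the origin is
\[
X_n(\delta)=\frac1\pi\int_{1/\delta\le|t|\le\delta\tau_n}\frac{U_n^+(t)}{t^2}\,dt .
\]
It is nondecreasing in $\delta$, and bounded by \eqref{e:apriori}.

\begin{theorem}\label{t:loc}
Assume \eqref{e:H}, and let $\delta$ be small enough.

\emph{(a)} We have
\[
\limsup_{n\to\infty}X_n(\delta)\le CW(2\sqrt\delta)+\frac C{\log(1/\delta)} .
\]

\emph{(b)} If $\tau_n\sim n$, then
\[
W(\delta)\le C\sup_{n\ge1/\delta}X_n(C\delta)+C\delta\log(1/\delta).
\]
\end{theorem}

For (a) we need a covering lemma, which selects peaks near which a function grows slowly.

\begin{lemma}\label{l:cov}
Let $\varphi\ge0$ be continuous on $[0,\infty)$ and tend to $0$ at infinity. There is an at most countable set of points $\xi_j$, with $\varphi_j:=\varphi(\xi_j)>0$, such that for all $\xi\ge0$ and $i\ne j$,
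\begin{gather}
\varphi(\xi)\le\sup_l\Phi_l(\xi),\quad\text{where}\quad\Phi_l(\xi)=\frac{4\varphi_l^3}{(\varphi_l+|\xi-\xi_l|)^2},\label{e:c1}\\
|\xi_i-\xi_j|\ge\max\{\varphi_i,\varphi_j\},\label{e:c2}\\
\varphi(\xi)\le4\varphi_j+\varphi_j^{1/3}|\xi-\xi_j|^{2/3}.\label{e:c3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\xi_j$ maximize $\varphi$ on the closed complement of $G_1\cup\dots\cup G_{j-1}$, where $G_i=\{\varphi<\Phi_i\}$. Stop if $\varphi$ has no positive value there. For $i<j$ we have $\varphi_j\le\varphi_i$ and $\xi_j\notin G_i$, so
\begin{equation}\label{e:c4}
\varphi_i+|\xi_j-\xi_i|\ge2\varphi_i^{3/2}\varphi_j^{-1/2}\ge2\varphi_i .
\end{equation}
This proves \eqref{e:c2}. If the process is infinite, \eqref{e:c2} and the decay of $\varphi$ force $\varphi_j\to0$. So every point where $\varphi>0$ lies in some $G_j$, which proves \eqref{e:c1}.

Suppose that $\varphi(\xi)>4\varphi_j$. Then $\xi\in G_i$ for some $i<j$. For the first such $i$ we have $\varphi(\xi)\le\varphi_i$ and
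\[
\varphi_i+|\xi-\xi_i|<2\varphi_i^{3/2}\varphi(\xi)^{-1/2}<\varphi_i^{3/2}\varphi_j^{-1/2}.
\]
Subtracting this from \eqref{e:c4} gives $|\xi-\xi_j|\ge\varphi(\xi)^{3/2}\varphi_j^{-1/2}$, and \eqref{e:c3} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:loc}(a)]
We treat $t>0$; the case $t<0$ is the same. Write $\tau=\tau_n$, and apply the lemma to $\varphi(\xi)=e^{-\xi}U_n^+(e^\xi)$. By \eqref{e:apriori}, $\varphi\le C_1$ for some $C_1\ge1$. Put
\[
t_j=e^{\xi_j},\qquad H_j=U_n(t_j)=\varphi_jt_j,\qquad\xi_-=\tfrac12\log(1/\delta),\qquad\xi_+=\log\tau-\xi_- .
\]
We must estimate the integral of $\varphi$ over $Q=[2\xi_-,\xi_+-\xi_-]$. Call $j$ \emph{good} if $\xi_-\le\xi_j\le\xi_+$ and $H_j\ge H$, where the constant $H$ is chosen below.

Let $\xi\in Q$, and suppose that $j$ is not good. We claim that
\[
\Phi_j(\xi)\le C\min\{\xi-\xi_-,\xi_+-\xi\}^{-2}.
\]
This is clear if $\xi_j\notin[\xi_-,\xi_+]$ or $\xi_j<\xi/2$. In the remaining case $\Phi_j(\xi)\le4\varphi_j\le4He^{-\xi/2}\le C/\xi^2$. Since $\int_\R\Phi_j=8\varphi_j^2$, \eqref{e:c1} gives
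\begin{equation}\label{e:good}
\int_Q\varphi\le8\sum_{j\text{ good}}\varphi_j^2+\frac C{\xi_-}.
\end{equation}
We shall attach a thin interval to each good $j$.

\emph{Step 1: growth near $t_j$.} We may assume that $t_j\ge\delta^{-1/2}\ge2$. Let $r_j=H_j/(4C_1)\le t_j/4$. For real $t$ with $|t-t_j|\le t_j/2$, we have $|\log t-\xi_j|\le2|t-t_j|/t_j$. So \eqref{e:c3} gives
\[
U_n^+(t)\le6H_j+3H_j^{1/3}|t-t_j|^{2/3}.
\]
Let $|z-t_j|\le r_j$ and $\im z>0$. These $t$ contribute at most $6H_j+CH_j^{1/3}r_j^{2/3}$ to $\cP_zU_n^+$. For all other $t$ we have $|t-z|\ge c(1+|t|)$, so by \eqref{e:apriori} they contribute at most $Cr_j$. By \eqref{e:poi} and symmetry, there is $C_2\ge1$ such that
\begin{equation}\label{e:disc}
U_n(z)\le C_2H_j,\qquad|z-t_j|\le r_j .
\end{equation}

\emph{Step 2: a polynomial of low degree.} Let $f(z)=\cK_n(z,t_j)\cK_n(t_j,t_j)^{-1/2}$. Then
\[
|f|\le e^{U_n},\qquad f(t_j)=e^{H_j},\qquad\int f(\tau s)^2\,d\sigma(s)=\frac1{K_n(0,0)} .
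\]
Put
\[
D=e^{6C_2},\qquad J=[t_j-r_j/D,\,t_j+r_j/D],\qquad I_j=J/\tau,\qquad N=DC_1\tau/3 .
\]
Then $N\ge\tau$ is independent of $j$, and $k:=\lceil N|I_j|\rceil=\lceil H_j/6\rceil$. With $d=d(I_j)$, we have $|I_j|\le d$ and $1/\tau\le d\le1$.

Let $T$ be the Taylor polynomial of $f$ at $t_j$ of order $k$. By \eqref{e:disc} and Cauchy's estimates, $|f-T|\le e^{C_2H_j}D^{-k}\le1$ on $J$. Hence, by \eqref{e:dbl} and \eqref{e:tau},
\begin{equation}\label{e:T}
\int_{I_j}T(\tau s)^2\,d\sigma(s)\le\frac2{K_n(0,0)}+2m(2d)\le C_3m(d).
\end{equation}

\emph{Step 3: thinness.} Write $e^{-H_j}T(t)=\prod_i(t-z_i)/(t_j-z_i)$, and let $t\in J$. A factor with $|z_i-t_j|<|J|$ has modulus at least $|t-z_i|/|J|$. Every other factor has modulus at least $\frac12\ge|t-t_j|/|J|$. Replace the zeros of the second kind by $t_j$, add zeros at $t_j$ if $\deg T<k$, and return to the variable $s$. We obtain a real monic $q$ of degree $k$ with
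\[
|q(s)|\le|I_j|^ke^{-H_j}|T(\tau s)|,\qquad s\in I_j .
\]
Now $16^{2k}\le256e^{H_j}$, and $C_3$ does not depend on $H$. If we choose $H=\log(256C_3)$, then \eqref{e:T} shows that $I_j$ is $N$-thin.

The logarithm of each point of $J$ is within $\varphi_j/(2C_1D)$ of $\xi_j$. So the $I_j$ are disjoint, by \eqref{e:c2}. They lie in $[1/(2\sqrt\delta N),2\sqrt\delta]$, and $|I_j|/d(I_j)\ge\varphi_j/(2C_1D)$. Therefore the sum in \eqref{e:good} is at most $CW(2\sqrt\delta)$.
\end{proof}

We shall twice use the following inequality. If $q$ is monic of degree $k$ and $F\subset\R$ is bounded with $|F|>0$, then
\begin{equation}\label{e:logq}
\frac1{|F|}\int_F\log|q(s)|\,ds\ge k\log\frac{|F|}{2e}.
\end{equation}
Indeed, for a linear factor the integral is least when the zero is real and $F$ is an interval centred at it.

\begin{proof}[Proof of Theorem \ref{t:loc}(b)]
Take a nonempty family of $N$-thin intervals as in the definition of $W(\delta)$; then $N\ge\delta^{-2}$. Those with $N|I|<1$ contribute at most
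\[
\frac4N\int_{|s|\ge1/(\delta N)}\frac{ds}{s^2}=8\delta .
\]
Let $I$ be one of the others, let $d=d(I)$, and let $q$ satisfy \eqref{e:thin}. We may assume that the zeros of $q$ lie in $I$, since moving each to the nearest point of $I$ does not increase $|q|$ there.

Fix $b\ge1$ with $S\subset[1-b,b-1]$. Choose an odd integer $\ell$ between $64b/|I|$ and $66b/|I|$, and let
\[
\chi(s)=\frac{\sin(\ell\arcsin(s/b))}{\ell s/b}.
\]
This is a polynomial of degree $\ell-1$, with $\chi(0)=1$ and $|\chi(s)|\le\min\{1,|I|/(64|s|)\}$ on $[-b,b]$. For $t$ in the middle half $I'$ of $I$, put
\[
P(s)=q(s)\chi(s-t)^{k+L}.
\]
As $1\le k\le2N|I|$, its degree is at most $(k+L)\ell\le C_4N$. Let $n=\lfloor C_4N\rfloor+1$ and $\tau=\tau_n\sim N$.

For $s\in S\setminus I$ we have $|q(s)|\le(4|s-t|)^k$, so
\[
|P(s)|\le(|I|/16)^k\min\{1,d/|s-t|\}^L .
\]
On $I$ we have $|P|\le|q|$. Using \eqref{e:thin}, and \eqref{e:dbl} on dyadic ranges of $|s-t|$, we get $\int P^2d\sigma\le C(|I|/16)^{2k}m(d)$. Now $K_n(t,t)\ge P(t)^2/\int P^2d\sigma$, and $m(d)K_n(0,0)\le C(1+\tau d)^L$. Thus
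\[
U_n(\tau t)\ge\log|q(t)|+k\log\frac{16}{|I|}-C\log(2+\tau d),\qquad t\in I'.
\]
Averaging over $I'$ by \eqref{e:logq} gives
\[
N|I|\log\frac4e\le\frac2{|I|}\int_{I'}\big(U_n^+(\tau t)+C\log(2+\tau|t|)\big)\,dt .
\]
Multiply by $|I|/(Nd^2)$, sum over $I$, and substitute $u=\tau t$. We find that
\[
\sum_I\Big(\frac{|I|}{d(I)}\Big)^2\le C\,\frac\tau N\int_{\tau/(\delta N)\le|u|\le\delta\tau}\frac{U_n^+(u)+\log(2+|u|)}{u^2}\,du .
\]
Since $\tau\sim N$ and $n\ge1/\delta$, this proves (b).
\end{proof}

\section{Scaling}

In this section we identify $\tau_n$, and then prove Theorem \ref{t:main}. Assume that $\capa S>0$, and let $g=g_S$. Since $g$ is, up to a constant, the logarithmic potential of a measure on $\R$, we have $g(iy)=\cP_{iy}g$. By monotone convergence,
\[
\kappa_0:=\lim_{y\to0+}\frac{g(iy)}y=\frac1\pi\int_\R\frac{g(s)}{s^2}\,ds\in(0,\infty].
\]

\begin{theorem}\label{t:scale}
Assume \eqref{e:H}. Then $\liminf_{n\to\infty}\tau_n/n\ge\kappa_0$. If $\kappa_0<\infty$, then $\tau_n/n\to\kappa_0$ if and only if $\sigma$ is regular and \emph{(W)} holds.
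\end{theorem}

\begin{proof}
Put $v_n(z)=\frac12\log(\sigma(\R)K_n(z,\bar z))\ge0$, and
\[
V_n(\delta)=\frac1{\pi n}\int_{|s|\ge\delta}\frac{v_n(s)}{s^2}\,ds,\qquad\kappa_\delta=\frac1\pi\int_{|s|\ge\delta}\frac{g(s)}{s^2}\,ds .
\]
By \eqref{e:dbl} and \eqref{e:tau},
\begin{equation}\label{e:vU}
|v_n(s)-U_n^+(\tau_ns)|\le C\log\tau_n .
\end{equation}
So \eqref{e:int}, with $R=1/\delta$, gives
\begin{equation}\label{e:split}
\lim_{\delta\to0+}\limsup_{n\to\infty}\Big|X_n(\delta)+\frac n{\tau_n}V_n(\delta)-1\Big|=0 .
\end{equation}

The Fekete polynomials $F_n$ of $S$ satisfy $(|F_n(s)|/\|F_n\|_S)^{1/n}\to e^{g(s)}$ for $s\notin S$ \cite[Theorem 5.5.7]{R}. Also $g=0$ a.e.\ on $S$. By the extremal property of $K_n$,
\begin{equation}\label{e:fek}
\liminf_{n\to\infty}v_n(s)/n\ge g(s)\quad\text{for a.e. }s\in\R .
\end{equation}
Fatou's lemma gives $\liminf_nV_n(\delta)\ge\kappa_\delta$. As $X_n\ge0$ and $\kappa_\delta\uparrow\kappa_0$, the first assertion follows from \eqref{e:split}. Now let $\kappa_0<\infty$.

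\emph{Sufficiency.} If $\sigma$ is regular, then $\limsup_n|p_n(s)|^{1/n}\le e^{g(s)}$ for a.e.\ $s\in\R$ \cite[Theorem 3.1.1]{ST}. Hence $v_n/n\to g$ a.e. Moreover, $\gamma_n\le C^{n+1}$ and the zeros of $p_n$ are bounded, so
\begin{equation}\label{e:dom}
v_n(s)\le n(C+\log^+|s|).
\end{equation}
By dominated convergence, $V_n(\delta)\to\kappa_\delta$. If (W) also holds, then Theorem \ref{t:loc}(a) and \eqref{e:split} give $\tau_n/n\to\kappa_0$.

\emph{Necessity.} Suppose that $\tau_n/n\to\kappa_0$. Then \eqref{e:split} and $\liminf_nV_n(\delta)\ge\kappa_\delta$ give
\[
\lim_{\delta\to0+}\limsup_{n\to\infty}X_n(\delta)=0,\qquad\limsup_{\delta\to0+}\limsup_{n\to\infty}V_n(\delta)\le\kappa_0 .
\]
The first relation, the monotonicity of $X_n$ in $\delta$, and Theorem \ref{t:loc}(b) give (W).

In the second, write $s^{-2}=(1+s^2)^{-1}+s^{-2}(1+s^2)^{-1}$, and apply \eqref{e:fek} and Fatou's lemma to the last term. We obtain
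\[
\limsup_{\delta\to0+}\limsup_{n\to\infty}\frac1{\pi n}\int_{|s|\ge\delta}\frac{v_n(s)}{1+s^2}\,ds\le\frac1\pi\int_\R\frac{g(s)}{1+s^2}\,ds=g(i).
\]
By \eqref{e:apriori} and \eqref{e:vU}, the range $|s|<\delta$ would add at most $C\delta^2$ to the inner limit. Since $v_n(i)\le\cP_iv_n$ by \eqref{e:poi}, we conclude that $\limsup_n|p_n(i)|^{1/n}\le e^{g(i)}$.

The functions $n^{-1}\log|p_n|-g$ are harmonic outside the convex hull of $S$, including at $\infty$. For every measure their lower limit is nonnegative, locally uniformly there \cite[Theorem 1.1.4]{ST}. We have just shown that they tend to $0$ at $i$. By Harnack's inequality they tend to $0$ at $\infty$. That is, $\gamma_n^{1/n}\capa S\to1$, and $\sigma$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\sigma$ be the even measure of Section 1. Then $m(r)=M(r^2/2)$ and $p_{2n}(s)=\pm p_n^\mu(1-s^2/2)$, while $p_{2n+1}$ is odd. Hence
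\begin{equation}\label{e:even}
K_n^\mu(1-z^2/2,1-\zeta^2/2)=\tfrac12\big(K_{2n}(z,\zeta)+K_{2n}(z,-\zeta)\big).
\end{equation}
Also $g_S(s)=\frac12g_\Sigma(1-s^2/2)$, so that $\kappa_0=\kappa/2$ and $(\capa S)^2=2\capa\Sigma$. Since $\gamma_{2n}=2^{-n}\gamma_n^\mu$ and $\gamma_n\le C\gamma_{n+1}$, the measure $\sigma$ is regular if and only if $\mu$ is.

Suppose that $M$ is regularly varying with index $\alpha+1$. Then \eqref{e:H} holds with $\nu=\alpha+1$. The identity $zJ_\alpha'(z)=\alpha J_\alpha(z)-zJ_{\alpha+1}(z)$ shows that
\[
\frac{\KK(z,\zeta)+\KK(z,-\zeta)}2=\frac{z^2\Lambda_{\alpha+1}(z)\Lambda_\alpha(\zeta)-\zeta^2\Lambda_{\alpha+1}(\zeta)\Lambda_\alpha(z)}{z^2-\zeta^2}=\frac{\JJ_\alpha^*(z^2,\zeta^2)}{\JJ_\alpha^*(0,0)}.
\]
By \eqref{e:elw} and \eqref{e:even}, the limit in (I) holds with $\tau_{2n}$ in place of $\kappa n$. So (I) holds if $\tau_{2n}/(\kappa n)\to1$. Conversely, (I) implies $\tau_{2n}/(\kappa n)\to1$, by Hurwitz's theorem applied to the zero of $K_n^\mu(\cdot,1)$ nearest to $1$. As $\tau_{n+1}/\tau_n\to1$, we see that (I) is equivalent to $\tau_n/n\to\kappa_0$. By Theorem \ref{t:scale}, this is equivalent to regularity together with (W). Then \eqref{e:chr} follows from \eqref{e:tau}.

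It remains to show that (I) implies the regular variation of $M$. Let $\varepsilon_n=1/(2\kappa^2n^2)$. Let $1=x_0>x_1>\cdots$ be the zeros of $(x-1)K_n^\mu(x,1)$, and let $\lambda_i=1/K_n^\mu(x_i,x_i)$. The Markov--Stieltjes inequalities \cite[Section I.5]{Fr} state that
\[
\sum_{i<j}\lambda_i\le M(1-x_j)\le\sum_{i\le j}\lambda_i .
\]
Let $a_0=0$, and let $\sqrt{a_i}$ be the $i$th positive zero of $J_{\alpha+1}$. By (I) and Hurwitz's theorem, for each fixed $i$,
\[
\frac{1-x_i}{\varepsilon_n}\to a_i,\qquad K_n^\mu(1,1)\lambda_i\to\frac{\JJ_\alpha^*(0,0)}{\JJ_\alpha^*(a_i,a_i)} .
\]
As $i\to\infty$, we have $a_i/(\pi i)^2\to1$ and $2\pi a_i^{\alpha+1/2}\JJ_\alpha^*(a_i,a_i)\to1$. Summing over $i$, we find a constant $C_5>0$ such that
\[
\lim_{a\to\infty}\limsup_{n\to\infty}\big|a^{-\alpha-1}K_n^\mu(1,1)M(a\varepsilon_n)-C_5\big|=0 .
\]
Thus, for fixed $\lambda>0$, all limit points of $M(\lambda a\varepsilon_n)/M(a\varepsilon_n)$ are as close as we please to $\lambda^{\alpha+1}$ when $a$ is large. Since $M$ is monotone and $\varepsilon_{n+1}/\varepsilon_n\to1$, it follows that $M(\lambda t)/M(t)\to\lambda^{\alpha+1}$ as $t\to0+$.
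\end{proof}

\section{Exceptional sets}

We now show that (W) is controlled by the set where the density $\sigma'$ is small, and deduce the remaining theorems.

\begin{lemma}\label{l:Z}
Let $Z$ be a measurable set such that $\sigma'(s)\ge c\,m(|s|)/|s|$ for almost every $s\notin Z$ near $0$. Let $W_Z(\delta)$ be the supremum of $\sum(|I|/d(I))^2$ over finite families of disjoint closed intervals $I\subset[-\delta,\delta]$ with $|I|\le d(I)$ and $|I\cap Z|>|I|/2$. Then for small $\delta$,
\[
W(\delta)\le W_Z(\delta)+C\delta\log(1/\delta).
\]
\end{lemma}

\begin{proof}
Let $I$ be $N$-thin, let $d=d(I)$, and suppose that $F=I\setminus Z$ has measure at least $|I|/2$. By Jensen's inequality and \eqref{e:logq},
\[
\int_Iq^2\,d\sigma\ge\frac{c\,m(d)}{2d}\int_Fq^2\,ds\ge\frac{c\,m(d)|I|}{4d}\Big(\frac{|I|}{4e}\Big)^{2k}.
\]
Comparison with \eqref{e:thin} gives $(4/e)^{2k}\le Cd/|I|$. If $N|I|\ge1$, then $d/|I|\le Nd$. So in every case $N|I|\le C\log(2+Nd)$. Such intervals therefore contribute to $W(\delta)$ at most
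\[
\frac CN\int_{|s|\ge1/(\delta N)}\frac{\log(2+N|s|)}{s^2}\,ds\le C\delta\log(1/\delta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dini}]
(a) If $x=1-s^2/2$, then $|s|\sigma'(s)=(1-x)w(x)$ and $m(|s|)=M(1-x)$. So the lemma applies with $Z$ the preimage of the set $\{(1-x)w(x)<cM(1-x)\}$. Consider the intervals in a family for $W_Z(\delta)$ that have $r\le d(I)<2r$. Their total length is at most
\[
2\,|Z\cap\{r\le|s|\le4r\}|\le32\,r\,\Theta(8r^2),
\]
so they contribute at most $C\Theta(8r^2)^2$. Sum over dyadic $r\le\delta$. Since $t\Theta(t)$ is nondecreasing, we get
\[
W_Z(\delta)\le C\int_0^{16\delta^2}\Theta(t)^2\,\frac{dt}t\to0 .
\]
Thus (W) holds, and Theorem \ref{t:main} applies.

(b) For $j\ge2$, let $t_j=2^{-j}$ and $\eta_j=\Theta_0(t_j/2)/8$. Then $\eta_j\to0$ and $\sum\eta_j^2=\infty$. Choose a smooth $h$ with $0<h\le1$ as follows. It equals a constant $\epsilon_j$, fixed below, when $1-x\in[t_j,(1+\eta_j)t_j]$. It equals $1$ unless $1-x$ lies in one of the disjoint intervals $((1-\eta_j/2)t_j,(1+3\eta_j/2)t_j)$.

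Those of the latter intervals that meet $[0,t]$ have $t_j\le2t$, and so have total length at most $t\Theta_0(t)$. Whatever the $\epsilon_j$ are, $\mu$ is regular because $w>0$ in $(-1,1)$. Likewise $M(t)/t^{\alpha+1}\to2^\beta/(\alpha+1)$, and $M(t_j)\ge ct_j^{\alpha+1}$ with $c$ independent of the $\epsilon_j$.

The intervals $I_j=[\sqrt{2t_j},\sqrt{2(1+\eta_j)t_j}]$ satisfy $\eta_j/3\le|I_j|/d(I_j)\le1$. Split the indices into consecutive finite blocks, with $\sum\eta_j^2\ge i$ over the $i$th block. Choose $N_i$ so that $N_id(I_j)\ge i$ throughout that block. Then choose the $\epsilon_j$ of the block so small that each of its intervals $I_j$ is $N_i$-thin. This is possible because $\sigma(I_j)\le C\epsilon_j$. With these choices, $W(\delta)=\infty$ for every $\delta$.

By Theorem \ref{t:scale}, $\tau_n\ge cn$. If also $\tau_n=O(n)$, then Theorem \ref{t:loc}(b) and \eqref{e:apriori} would make $W(\delta)$ finite for small $\delta$. Hence $\tau_n/n$ is unbounded, and so is $\tau_{2n}/n$. Finally, $K_n^\mu(1,1)\sim\tau_{2n}^{2\alpha+2}$ by \eqref{e:tau}.
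\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bulk}]
Let $E_j=\{w\ge1/j\}$. Let $F_j$ be the set of $x$ such that $|I\cap E_j|\ge|I|/2$ for every closed interval $I\ni x$ of length at most $1/j$. This set is compact. By the Lebesgue density theorem, almost every point with $w>0$ lies in some $F_j$. By the theorem of Marcinkiewicz \cite[Chapter I, \S2.3]{S},
\begin{equation}\label{e:mar}
\int_{-1}^1\frac{\dist(x+s,F_j)}{s^2}\,ds<\infty
\end{equation}
for almost every $x\in F_j$. Fix such $j$ and $x$. Discarding a further null set, we may assume that the distribution functions of $\mu$ and $\omega$ are differentiable at $x$, with derivatives $w(x)>0$ and $\omega'(x)$, and that $g_\Sigma(x)=0$.

Let $\sigma$ be the translate of $\mu$ that moves $x$ to $0$. Then \eqref{e:H} holds with $\nu=1/2$. Here $\KK(z,\zeta)=\sin(z-\zeta)/(z-\zeta)$, and by \eqref{e:tau} we may take
\[
\tau_n=\pi w(x)K_n^\mu(x,x).
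\]
Since $\partial_yg_\Sigma(x+iy)$ is $\pi$ times the Poisson integral of $\omega$, Fatou's theorem gives $\kappa_0=\pi\omega'(x)<\infty$.

Lemma \ref{l:Z} applies with $Z=\{s:x+s\notin E_j\}$. Let $\delta<1/j$, and let $I$ be one of the intervals allowed in $W_Z(\delta)$. Then $x+I$ does not meet $F_j$, so $\int_I\dist(x+s,F_j)\,ds\ge|I|^2/4$. Hence, by \eqref{e:mar},
\[
W_Z(\delta)\le16\int_{-\delta}^\delta\frac{\dist(x+s,F_j)}{s^2}\,ds\to0 .
\]
So (W) holds. If $\mu$ is regular, Theorem \ref{t:scale} gives $\tau_n/n\to\pi\omega'(x)$. This is \eqref{e:mnt}, and the sine kernel limit follows from \eqref{e:elw}.

Without regularity, Jensen's inequality and \eqref{e:logq}, applied on $E_j$, still give $\gamma_n\le C^{n+1}$. So \eqref{e:dom} holds, and $V_n(\delta)$ is bounded in $n$ for each $\delta$. By Theorem \ref{t:loc}(a) and \eqref{e:split}, we can fix $\delta$ so that $(n/\tau_n)V_n(\delta)\ge1/2$ for all large $n$. Thus $\tau_n=O(n)$.
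\end{proof}

\begin{thebibliography}{99}

\bibitem{B} M. Benedicks, \emph{Positive harmonic functions vanishing on the boundary of certain domains in $\R^n$}, Ark. Mat. 18 (1980), 53--72.

\bibitem{BN} R. Bessonov and A. Nicolau, \emph{From local to global asymptotic behaviour of orthogonal polynomials}, arXiv:2606.04640.

\bibitem{BM} A. Beurling and P. Malliavin, \emph{On the closure of characters and the zeros of entire functions}, Acta Math. 118 (1967), 79--93.

\bibitem{CT} L. Carleson and V. Totik, \emph{H\"older continuity of Green's functions}, Acta Sci. Math. (Szeged) 70 (2004), 557--608.

\bibitem{D} T. Danka, \emph{Universality limits for generalized Jacobi measures}, Adv. Math. 316 (2017), 613--666.

\bibitem{DT} T. Danka and V. Totik, \emph{Christoffel functions with power type weights}, J. Eur. Math. Soc. 20 (2018), 747--796.

\bibitem{ELS} B. Eichinger, M. Luki\'c and B. Simanek, \emph{An approach to universality using Weyl $m$-functions}, Ann. of Math. (2026); arXiv:2108.01629.

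\bibitem{ELW} B. Eichinger, M. Luki\'c and H. Woracek, \emph{Necessary and sufficient conditions for universality limits}, Invent. Math.; arXiv:2409.18045.

\bibitem{F} E. Findley, \emph{Universality for locally Szeg\H{o} measures}, J. Approx. Theory 155 (2008), 136--154.

\bibitem{Fr} G. Freud, \emph{Orthogonal Polynomials}, Pergamon Press, Oxford, 1971.

\bibitem{KV} A. B. J. Kuijlaars and M. Vanlessen, \emph{Universality for eigenvalue correlations from the modified Jacobi unitary ensemble}, Int. Math. Res. Not. 2002, no. 30, 1575--1600.

\bibitem{Lub} D. S. Lubinsky, \emph{A new approach to universality limits at the edge of the spectrum}, Contemp. Math. 458 (2008), 281--290; arXiv:math/0701169.

\bibitem{MNT} A. M\'at\'e, P. Nevai and V. Totik, \emph{Szeg\H{o}'s extremum problem on the unit circle}, Ann. of Math. 134 (1991), 433--453.

\bibitem{P} A. Poltoratski, \emph{A problem on completeness of exponentials}, Ann. of Math. 178 (2013), 983--1016.

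\bibitem{R} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, Cambridge, 1995.

\bibitem{ST} H. Stahl and V. Totik, \emph{General Orthogonal Polynomials}, Cambridge University Press, Cambridge, 1992.

\bibitem{S} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, Princeton, 1970.

\bibitem{T1} V. Totik, \emph{Asymptotics for Christoffel functions for general measures on the real line}, J. Anal. Math. 81 (2000), 283--303.

\bibitem{T2} V. Totik, \emph{Metric properties of harmonic measures}, Mem. Amer. Math. Soc. 184 (2006), no. 867.

\end{thebibliography}
\end{document}
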